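\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newtheorem{mthm}{Theorem}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[lem]{Definition}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathbb H}
\def\K{\mathcal K}
\def\E{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\adj}{adj}

\title[Brunn--Minkowski in the 3-sphere]{The Brunn--Minkowski inequality for products of convex bodies in the 3-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On the group $S^3$ of unit quaternions, the convolution of constructible functions takes the indicator functions of two convex bodies to that of their product set. The multiplicative kinematic formulas of Bernig and Lebovici give the volume and surface area of this set on average over the relative positions of the bodies. We prove sharp inequalities that hold in every position. The main one is a Brunn--Minkowski inequality: for convex bodies of any prescribed volumes, the product has least volume exactly when both are geodesic balls. It follows from a noncommutative form of Minkowski's quadratic inequality, which comes from a Hodge index theorem on the Hopf bundle. We also obtain sharp Wulff and Petty inequalities, a Brunn--Minkowski inequality for surface area, and a pointwise error bound for the kinematic formulas.
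\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context}
The theory of Minkowski addition in Euclidean space consists of identities, such as the additive kinematic formulas, and of inequalities, such as those of Brunn--Minkowski and Alexandrov--Fenchel \cite{Sch}. Both are governed by the convolution of valuations. The identities are dual to it \cite{BF}, and the Alexandrov--Fenchel inequality is one of its Hodge--Riemann relations \cite{BKW}.

The identities have counterparts on Lie groups. Alesker and Bernig \cite{AB} defined the convolution of valuations in this setting, and Bernig, Faifman and Kotrbat\'y \cite{BFK} used it to compute volumes of tubes. Bernig and Lebovici \cite{BL} showed that, under transversality assumptions, it agrees with the convolution of constructible functions with respect to the Euler characteristic. They proposed this operation as the substitute for Minkowski addition and proved kinematic formulas for it on $S^3$. For convex bodies $K,L\subset S^3$ the operation is very concrete. The set $K\cap zL^{-1}$ is convex, so
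\[
(\mathbf 1_K*\mathbf 1_L)(z)=\chi(K\cap zL^{-1})=\mathbf 1_{KL}(z),\qquad KL=\{xy:x\in K,\ y\in L\}.
\]
Such products also describe the composition of uncertain rotations \cite{FGMS}.

Less is known about inequalities. Kemperman's bound $V(KL)\ge V(K)+V(L)$ for the volume \cite{Kem} is modelled on the circle and is far from sharp on $S^3$. Jing, Tran and Zhang \cite{JTZ} and Machado \cite{Mac} found the asymptotically optimal growth of arbitrary sets whose measure tends to zero. Machado also proved the Euclidean Brunn--Minkowski inequality near the identity of a compact Lie group, up to an error that vanishes with the size of the neighborhood \cite[Thm.~1.5]{Mac}.

These results do not identify the extremal convex bodies, even among small ones. In Euclidean space all homothetic pairs are extremal, and on $S^3$ the choice between them is made by the error term, to which curvature and noncommutativity contribute at the same order. Moreover, $S^3$ has no dilations, and $KL$ need not be convex.

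\subsection{Contributions}
We show that the product of convex bodies in $S^3$ obeys exact inequalities at all scales. A \emph{convex body} is a compact, geodesically convex subset of an open hemisphere with nonempty interior. It is an \emph{ovaloid} if its boundary is smooth and has positive principal curvatures $\kappa_1,\kappa_2$. We write $V$ for volume, $A$ for boundary area, and $\rho(X)$ for the radius of a geodesic ball of volume $V(X)$.

\subsubsection*{The Brunn--Minkowski inequality}
Our main result is the following.

\begin{mthm}\label{thm:BM}
For all convex bodies $K,L\subset S^3$,
\[
\rho(KL)\ge\rho(K)+\rho(L).
\]
Equality holds if and only if $K$ and $L$ are geodesic balls.
\end{mthm}

Convexity cannot be dropped. A thin tube $T$ around a circle subgroup has $V(T^2)\approx4V(T)$, while a small ball grows by a factor close to $8$. The exact minimum over arbitrary sets, which is the subject of the strong Breuillard--Green conjecture (see \cite{JTZ}), is a different problem and is not treated here.

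When $L$ is a ball, Theorem~\ref{thm:BM} is the isoperimetric inequality for $K$. Letting $L$ shrink to a point with an arbitrary shape gives more. Denote by $n$ the outer unit normal of $K$. For a unit vector $e\in\Im\HH$, let $b_K(e)$ be the area of the image of $K$ in the Riemannian quotient $S^3/\exp(\R e)$.

\begin{mcor}\label{cor:Wulff}
Let $K\subset S^3$ be a convex body.
\begin{enumerate}
\item For every convex body $P\subset\Im\HH\cong\R^3$, with support function $h_P$ and volume $\frac{4\pi}3r_P^3$,
\[
\int_{\partial K}h_P(\bar x\,n(x))\,dA\ge4\pi r_P\sin^2\rho(K).
\]
\item We have
\[
\Big(\frac1{4\pi}\int_{S^2}b_K(e)^{-3}\,de\Big)^{-1/3}\ge\pi\sin^2\rho(K).
\]
\end{enumerate}
\end{mcor}

These are spherical versions of Wulff's inequality and Petty's projection inequality, and they are equalities for balls. Since the mean of $b_K$ is $A(K)/4$, part (ii) strengthens the isoperimetric inequality for convex bodies.

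\subsubsection*{The quadratic inequality}
Theorem~\ref{thm:BM} rests on a relation between three volumes and three areas.

\begin{mthm}\label{thm:quad}
If $K,L\subset S^3$ are ovaloids, then $KL$ has smooth boundary and
\[
\big(V(KL)-V(K)-V(L)\big)^2+\tfrac14\big(A(KL)-A(K)-A(L)\big)^2\ge A(K)A(L).
\]
\end{mthm}

Equality holds for any two balls. For small bodies the first term is of higher order, and one recovers Minkowski's inequality $V(K,L,B)^2\ge V(K,K,B)V(L,L,B)$ for mixed volumes in $\R^3$, where $B$ is the unit ball. By Heron's formula, the theorem says that $V(KL)-V(K)-V(L)$ is at least twice the area of the plane triangle with sides $\sqrt{A(K)}$, $\sqrt{A(L)}$, $\sqrt{A(KL)}$, whenever that triangle exists.

\subsubsection*{Kinematic formulas without averaging}
Let $M=\int\frac12(\kappa_1+\kappa_2)\,dA$ be the total mean curvature, and set
\[
W=\frac V{2\pi}+\frac M{4\pi},\qquad Z=\chi-\frac A{2\pi}+\frac{iM}{2\pi}.
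\]
On a ball of radius $r$ these take the values $r$ and $e^{2ir}$. The valuations $\chi,W,Z,\bar Z$ form a basis of the $\mathrm{SO}(4)$-invariant smooth valuations. In this basis, the nontrivial formulas of \cite[Thm.~6]{BL} for convex bodies read
\[
\int_{\mathrm{SO}(4)}W(K\cdot gL)\,dg=W(K)+W(L),\qquad
\int_{\mathrm{SO}(4)}Z(K\cdot gL)\,dg=Z(K)Z(L).
\]
We control the integrands themselves.

\begin{mthm}\label{thm:kin}
If $K,L\subset S^3$ are ovaloids, then $W(KL)=W(K)+W(L)$ and
\[
|Z(KL)-Z(K)Z(L)|^2\le\big(|Z(K)|^2-1\big)\big(|Z(L)|^2-1\big).
\]
\end{mthm}

Up to normalization, $|Z|^2-1$ is the deficit in Blaschke's inequality $M^2\ge A(4\pi-A)$; see \cite{Bla,Nat}.

\begin{mcor}\label{cor:area}
If two ovaloids satisfy $A(K)=4\pi\sin^2a$ and $A(L)=4\pi\sin^2b$ with $0<a,b<\pi/2$, then $A(KL)\ge4\pi\sin^2(a+b)$.
\end{mcor}

The proofs use several classical ideas. The fact that the left and right Gauss maps of a surface in $S^3$ differ by an area-preserving map goes back to Fubini \cite{Fub}. We lift this map to the Hopf bundle, where multiplication of bodies becomes composition. The lifts preserve a Hermitian form, which is a smooth analogue of Thurston's area form on flat cone metrics \cite{Thu}. We find its signature with spherical harmonics, as Hurwitz \cite{Hur} did for Minkowski's inequality. Finally, we pass from areas to volumes through inner parallel bodies, a method due to Bol \cite{Bol}.

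\subsection{Plan of the paper}
Section~\ref{sec:prelim} gathers background on convex bodies in $S^3$. Section~\ref{sec:product} describes the boundary of a product. The Hodge index theorem is proved in Section~\ref{sec:hodge}, and Section~\ref{sec:quad} derives Theorems~\ref{thm:quad} and~\ref{thm:kin} and Corollary~\ref{cor:area} from it. Theorem~\ref{thm:BM} and Corollary~\ref{cor:Wulff} are proved in Section~\ref{sec:BM}.

\section{Preliminaries}\label{sec:prelim}
This section fixes conventions and collects the standard facts that we need.

\subsection{Notations}
\begin{itemize}
\item The spheres $S^3\subset\HH$ and $S^2\subset\Im\HH$ have radius $1$. We write $du$ for the Haar probability measure of $S^3$, and identify $\C$ with $\R+\R i\subset\HH$.
\item For $\nu\in S^2$, the tangent plane $\nu^\perp\subset\Im\HH$ is oriented by the quarter turn $Jw=\nu w=-w\nu$.
\item $B_r$ is the closed ball of radius $r$ about $1$. Its volume is $v(r)=\pi(2r-\sin2r)$ and its boundary area is $v'(r)=4\pi\sin^2r$. We have $B_rB_s=B_{r+s}$ for $r+s\le\pi$.
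\item For a compact set $X$, its outer parallel set is $X^t=XB_t=B_tX$. We put $A(X)=\frac d{dt}\big|_{0^+}V(X^t)$ when this exists. For convex bodies and smooth domains it is the area of the boundary.
\item For a compact convex set $K$ of inradius $t_K$, its inner parallel sets are $K_t=\{x:xB_t\subset K\}$, where $0\le t\le t_K$.
\item Convergence of sets refers to the Hausdorff metric. Both $V$ and $A$ are continuous on convex bodies.
\end{itemize}

\subsection{Two classical inequalities}
The isoperimetric inequality \cite[\S10]{BZ} states that a convex body or smooth domain $X\ne S^3$ satisfies
\begin{equation}\label{eq:iso}
m(X):=\frac{A(X)}{v'(\rho(X))}\ge1,
\end{equation}
with equality only for balls. Kemperman's theorem \cite{Kem} states that $V(XY)\ge\min\{V(X)+V(Y),V(S^3)\}$ for nonempty compact sets. For convex bodies it gives
\begin{equation}\label{eq:kemp}
V(KL)\ge V(K)+V(L).
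\end{equation}

\subsection{Intersections of balls}
For $0<R<\pi/2$, let $\K_R$ be the family of nonempty intersections of closed balls of radius at most $R$. A member of $\K_R$ has a supporting ball of radius at most $R$ at each boundary point. If it is a smooth domain, it is therefore an ovaloid.

\begin{lem}\label{lem:balls}
Let $0<R<R'<\pi/2$.
\begin{enumerate}
\item Every convex body is the intersection of a decreasing sequence of sets $K^{(l)}\in\K_{R_l}$, with $R_l\uparrow\pi/2$.
\item If $K\in\K_R$, then $t\mapsto K_t$ is a continuous map $[0,t_K]\to\K_R$.
\item Every member of $\K_R$ is a limit of ovaloids in $\K_{R'}$.
\item If $K\in\K_R$ is an ovaloid and $0\le t<\pi/2-R$, then $K^t$ is an ovaloid.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Intersect all balls of radius at most $R_l$ that contain the body. Any exterior point is strictly separated from the body by a great sphere, so it is excluded for large $l$.

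(ii) The set $K_t$ is obtained by decreasing all radii by $t$. Left continuity follows from $K_t=\bigcap_{s<t}K_s$. If $t<t_K$, the open segment from a point of $K_t$ to an incenter lies in $\bigcup_{s>t}K_s$, which gives right continuity.

(iii) Increase the radii slightly and keep finitely many balls. This reduces us to the case $K=\{x\in S^3:\langle x,w_l\rangle\ge1,\ 1\le l\le N\}$, where $|w_l|\le1/\cos R'$ and all the inequalities are strict at some point. The smooth functions
\[
f_p(x)=-\frac1p\log\sum_le^{-p\langle x,w_l\rangle}
=\min_\lambda\Big(\Big\langle x,\sum_l\lambda_lw_l\Big\rangle+\frac1p\sum_l\lambda_l\log\lambda_l\Big),
\]
where $\lambda$ runs over probability vectors, converge uniformly to $\min_l\langle x,w_l\rangle$ as $p\to\infty$. Choose regular values $c_p\downarrow1$ of $f_p|_{S^3}$. The smooth domains $\{f_p\ge c_p\}$ converge to $K$, and they lie in $\K_{R'}$ by the second expression for $f_p$.

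(iv) The boundary of $K^t$ is the smooth surface of points $x\cos t+n(x)\sin t$ with $x\in\partial K$. Enlarging a supporting ball of $K$ at $x$ by $t$ gives a supporting ball of $K^t$ at this point. Hence $K^t\in\K_{R+t}$.
\end{proof}

\section{Products of ovaloids}\label{sec:product}
In this section, we attach to each ovaloid a map $S^3\to S^3$ so that products of bodies correspond to compositions of maps.

\subsection{Definition}
Let $X\subset S^3$ be a compact domain with smooth connected boundary. Its \emph{Gauss map} is $\gamma_X:\partial X\to S^2$, $x\mapsto\nu=\bar x\,n(x)$. Let $S$ be the shape operator, carried to $\nu^\perp$ by left translation. Differentiating $n=x\nu$ gives
\begin{equation}\label{eq:gauss}
d\nu=(S+J)(\bar x\,dx),\qquad\det(S+J)=1+\kappa_1\kappa_2.
\end{equation}

\begin{defi}
The domain $X$ is \emph{regular} if $\gamma_X$ is an orientation-preserving diffeomorphism. In that case we denote its inverse by $x_X$ and define
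\[
F_X:S^3\to S^3,\qquad F_X(u)=x_X(ui\bar u)\,u.
\]
\end{defi}

A regular domain has $\chi(X)=1$. By \eqref{eq:gauss}, the Gauss map of an ovaloid is an orientation-preserving covering of $S^2$, so ovaloids are regular. If $X$ is regular, then so is $X^t$ for small $t$, and $x_{X^t}(\nu)=x_X(\nu)e^{t\nu}$. Similarly $x_{B_r}(\nu)=e^{r\nu}$. Thus
\begin{equation}\label{eq:parallel}
F_{X^t}(u)=F_X(u)e^{it}=F_X(ue^{it}),\qquad F_{B_r}(u)=ue^{ir}.
\end{equation}

\subsection{The boundary of a product}
\begin{prop}\label{prop:product}
If $K$ and $L$ are ovaloids, then $KL$ is a regular domain, $F_{KL}=F_K\circ F_L$, and
\begin{equation}\label{eq:acute}
A(KL)\ge|A(K)-A(L)|.
\end{equation}
\end{prop}

\begin{proof}
For $y\in\partial L$ put $\mu=n_L(y)\bar y\in S^2$. Differentiating $n_L=\mu y$ gives $d\mu=(S'-J)(dy\,\bar y)$, where $S'$ is the shape operator of $L$ carried to $\mu^\perp$ by right translation. So $y\mapsto\mu$ is also an orientation-preserving diffeomorphism. Given $\mu\in S^2$, let $y$ be the corresponding point, and set $x=x_K(\mu)$ and $z(\mu)=xy$.

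We first show that $\mu\mapsto z(\mu)$ is a bijection onto $\partial(KL)$. Let $z\in\partial(KL)$. The ovaloids $K$ and $zL^{-1}$ meet, but their interiors do not. Hence they touch at a unique point $x=z\bar y$, with opposite normals. The outer normal of $zL^{-1}$ there is $z\overline{\mu y}=-x\mu$. So $\gamma_K(x)=\mu$, and $z=z(\mu)$ for a unique $\mu$.

Conversely, let $z=z(\mu)$. The great sphere orthogonal to $x\mu$ separates $K$ from $zL^{-1}$ and meets them only at $x$. Left multiplication by $xe^{t\mu}\bar x$ moves $x$ with velocity $x\mu$, so for small $t>0$ it carries $zL^{-1}$ into the open hemisphere opposite to $K$. Therefore $xe^{t\mu}y\notin KL$, and $z\in\partial(KL)$.

Next we compute
\[
\bar x\,dz\,\bar y=\bar x\,dx+dy\,\bar y=T\,d\mu,\qquad T=(S+J)^{-1}+(S'-J)^{-1}.
\]
Put $\lambda=(1+\det S)^{-1}$ and $\lambda'=(1+\det S')^{-1}$, both in $(0,1)$. Then
\[
T=\lambda\adj S+\lambda'\adj S'+(\lambda'-\lambda)J.
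\]
For a symmetric $2\times2$ matrix $N$ we have $\det(N+cJ)=\det N+c^2$, and the determinant is superadditive on positive definite matrices. Hence
\begin{align*}
\det T&\ge\lambda^2\det S+\lambda'^2\det S'+(\lambda-\lambda')^2\\
&=\lambda(1-\lambda')+\lambda'(1-\lambda)>|\lambda-\lambda'|.
\end{align*}
So $\mu\mapsto z(\mu)$ is an embedding. Since $KL$ has nonempty interior, it is a smooth domain, with outer normal $x\mu y$. The integrals of $\lambda$, $\lambda'$ and $\det T$ over $S^2$ are $A(K)$, $A(L)$ and $A(KL)$, which proves \eqref{eq:acute}.

Finally, $\gamma_{KL}(z)=\bar y\mu y=\gamma_L(y)$. Thus $\gamma_{KL}$ is the composition of the orientation-preserving diffeomorphisms $z\mapsto\mu\mapsto y\mapsto\gamma_L(y)$. If $\gamma_L(y)=ui\bar u$, then $F_L(u)=yu$ and $\mu=(yu)\,i\,\overline{yu}$. It follows that $F_K(F_L(u))=xyu=F_{KL}(u)$.
\end{proof}

\section{A Hodge index theorem}\label{sec:hodge}
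In this section, we introduce the Hermitian space on which the maps $F_X$ will act, and we determine its signature.

\subsection{Definition}
Write the Maurer--Cartan form of $S^3$ as $\bar u\,du=i\theta+\eta j$, with $\theta$ real and $\eta$ complex. The structure equations are
\begin{equation}\label{eq:MC}
d\theta=-i\,\eta\wedge\bar\eta,\qquad d\eta=-2i\,\theta\wedge\eta.
\end{equation}

\begin{defi}
Let $\E$ be the space of smooth complex $1$-forms $\alpha$ on $S^3$ with $d\alpha=-2i\,\theta\wedge\alpha$. We equip it with the Hermitian form
\[
Q(\alpha,\beta)=\int_{S^3}\theta\wedge\alpha\wedge\bar\beta\ \Big/\int_{S^3}\theta\wedge\eta\wedge\bar\eta.
\]
\end{defi}

We have $\eta\in\E$ and $Q(\eta,\eta)=1$. A smooth map $F:S^3\to S^3$ with $F^*\theta=\theta$ preserves the volume form $\theta\wedge d\theta$. It is therefore a covering, hence a diffeomorphism, and $F^*$ preserves $\E$ and $Q$.

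\subsection{Signature}
\begin{prop}\label{prop:hodge}
The form $Q$ is negative definite on $\{\alpha\in\E:Q(\alpha,\eta)=0\}$.
\end{prop}

\begin{proof}
Let $X_i,X_j,X_k$ be the left-invariant vector fields with values $i,j,k$ at $1$. The frame dual to $\theta,\eta,\bar\eta$ consists of $\xi=X_i$, $Y=\frac12(X_j-iX_k)$ and $\bar Y$. We have $[Y,\bar Y]=i\xi$, and the $L^2$-adjoint of $Y$ is $-\bar Y$. The Laplacian $\Delta=\xi^2+X_j^2+X_k^2$ commutes with these fields and satisfies
\begin{equation}\label{eq:lap}
4Y\bar Y=\Delta-\xi^2+2i\xi,\qquad4\bar YY=\Delta-\xi^2-2i\xi.
\end{equation}

Let $\alpha\in\E$. From $d^2\alpha=0$ we get $d\theta\wedge\alpha=0$, so $\alpha=a\eta+b\bar\eta$ for some functions $a,b$. Then $Q(\alpha,\eta)=\int a\,du$ and $Q(\alpha,\alpha)=\|a\|^2-\|b\|^2$. By \eqref{eq:MC}, the equation defining $\E$ amounts to
\[
\xi a=0,\qquad\xi b=-4ib,\qquad\bar Ya=Yb.
\]
The components $a_\lambda,b_\lambda$ in the eigenspace $\ker(\Delta+\lambda)$ satisfy the same equations. In particular $b_0=0$, and \eqref{eq:lap} gives
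\[
\lambda\|a_\lambda\|^2=4\|\bar Ya_\lambda\|^2=4\|Yb_\lambda\|^2=(\lambda-8)\|b_\lambda\|^2.
\]
If $Q(\alpha,\eta)=0$, then $a_0=0$, and we obtain
\[
Q(\alpha,\alpha)=-\sum_{\lambda>0}\frac8\lambda\|b_\lambda\|^2.
\]
This vanishes only if $b=0$, in which case $a=0$ as well.
\end{proof}

\begin{cor}\label{cor:CS}
If $\alpha,\beta\in\E$ and $Q(\alpha,\alpha)>0$, then $|Q(\alpha,\beta)|^2\ge Q(\alpha,\alpha)Q(\beta,\beta)$.
\end{cor}

\begin{proof}
Otherwise $\alpha$ and $\beta$ span a positive definite plane. Such a plane contains a nonzero vector orthogonal to $\eta$, contrary to Proposition~\ref{prop:hodge}.
\end{proof}

\section{The quadratic inequality and the kinematic formulas}\label{sec:quad}
In this section, we express the invariant valuations through $Q$ and apply the Hodge index theorem.

\subsection{Invariant valuations}
\begin{lem}\label{lem:Z}
If $X$ is a regular domain, then $F_X^*\theta=\theta$ and $Z(X)=Q(\eta,F_X^*\eta)$.
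\end{lem}

\begin{proof}
Write $F=F_X$, $\nu=ui\bar u$, $x=x_X(\nu)$ and $\bar x\,dx=T\,d\nu$. The map $w\mapsto u\,wj\,\bar u$ is an orientation-preserving isometry $\C\to\nu^\perp$, and
\[
\bar F\,dF=\bar u(\bar x\,dx)u+\bar u\,du,\qquad\bar u\,d\nu\,u=-2i\eta j.
\]
Hence $F^*\theta=\theta$ and, under this isometry, $F^*\eta-\eta=T(-2i\eta)$.

Write $F^*\eta=\bar c\,\eta+b\,\bar\eta$. Since $F^*d\theta=d\theta$, we have $|c|^2-|b|^2=1$. Taking determinants gives
\begin{equation}\label{eq:detT}
4\det T=|c-1|^2-|b|^2=2-2\Re c.
\end{equation}
The map $u\mapsto\nu$ sends $du$ to the uniform probability measure on $S^2$. So the number $q=Q(\eta,F^*\eta)=\int c\,du$ satisfies $A(X)=2\pi(1-\Re q)$.

Right multiplication by $e^{it}$ pulls $\eta$ back to $e^{-2it}\eta$. By \eqref{eq:parallel}, it follows that $A(X^t)=2\pi(1-\Re(e^{2it}q))$ for small $t$. Differentiating at $t=0$ gives $2M(X)=4\pi\Im q$. Thus $q=Z(X)$.
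\end{proof}

\begin{lem}\label{lem:W}
If $K$ and $L$ are ovaloids, then $W(KL)=W(K)+W(L)$.
\end{lem}

\begin{proof}
Consider a smooth one-parameter family of regular domains. We keep the notation of the last proof and denote the derivative in the parameter by a dot. The function $f=\theta(\dot F)=\langle\bar x\dot x,\nu\rangle$ is the normal speed of the boundary. By \eqref{eq:detT},
\[
\dot V=4\pi\int f\det T\,du=2\pi\int f\,(1-\Re c)\,du.
\]
With $g=\eta(\dot F)$, Cartan's formula and \eqref{eq:MC} show that the derivative of $F^*\eta$ is
\[
-2if\,F^*\eta+2ig\,\theta+dg.
\]
The last two terms integrate to zero against the closed form $\theta\wedge\bar\eta=\frac1{2i}d\bar\eta$. Hence $\dot Z=2i\int fc\,du$. Since $W=\frac V{2\pi}+\frac12\Im Z$, we find
\begin{equation}\label{eq:Wdot}
\dot W=\int\theta(\dot F)\,du.
\end{equation}

Now let $K$ move through ovaloids while $L$ stays fixed. We have $F_{KL}=F_K\circ F_L$, and $F_L$ preserves $du$. So \eqref{eq:Wdot} shows that $W(KL)-W(K)$ is constant. Every ovaloid can be deformed through ovaloids to any small ball $B_r$: interpolate support functions in a gnomonic chart, then translate. The constant is therefore $W(L^r)-r$ for all small $r$, and this tends to $W(L)$ as $r\to0$.
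\end{proof}

\subsection{Proofs of the inequalities}
Let $K$ and $L$ be ovaloids, and put $e_K=F_K^*\eta$ and $e_L=(F_L^{-1})^*\eta$. These elements of $\E$ satisfy $Q(e_K,e_K)=Q(e_L,e_L)=1$. Proposition~\ref{prop:product}, Lemma~\ref{lem:Z} and the invariance of $Q$ give
\begin{equation}\label{eq:gram}
Q(\eta,e_K)=Z(K),\qquad Q(e_L,\eta)=Z(L),\qquad Q(e_L,e_K)=Z(KL).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:quad}]
Set $\alpha=e_K-\eta$ and $\beta=\eta-e_L$. By \eqref{eq:gram}, we have $Q(\alpha,\alpha)=A(K)/\pi$, $Q(\beta,\beta)=A(L)/\pi$ and
\[
Q(\beta,\alpha)=Z(K)+Z(L)-Z(KL)-1.
\]
Substitute $\Re Z=1-A/2\pi$ and $\Im Z=2W-V/\pi$. The terms in $W$ cancel by Lemma~\ref{lem:W}, which leaves
\[
\pi Q(\beta,\alpha)=\tfrac12\big(A(KL)-A(K)-A(L)\big)+i\big(V(KL)-V(K)-V(L)\big).
\]
The theorem now follows from Corollary~\ref{cor:CS}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:kin}]
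The identity is Lemma~\ref{lem:W}. The forms $\alpha=e_K-\overline{Z(K)}\eta$ and $\beta=e_L-Z(L)\eta$ are orthogonal to $\eta$. They satisfy
\begin{gather*}
Q(\alpha,\alpha)=1-|Z(K)|^2,\qquad Q(\beta,\beta)=1-|Z(L)|^2,\\
Q(\beta,\alpha)=Z(KL)-Z(K)Z(L).
\end{gather*}
By Proposition~\ref{prop:hodge}, we have $|Z(K)|,|Z(L)|\ge1$, and the Cauchy--Schwarz inequality for $-Q$ gives the claim.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:area}]
Put $p=(|Z(K)|^2-1)^{1/2}$ and $q=(|Z(L)|^2-1)^{1/2}$. Since $M(K)>0$, we have $Z(K)=\cos2a+i(\sin^22a+p^2)^{1/2}$, and likewise for $L$. Theorem~\ref{thm:kin} and the Cauchy--Schwarz inequality in $\R^2$ yield
\begin{align*}
\Re Z(KL)&\le\cos2a\cos2b-(\sin^22a+p^2)^{1/2}(\sin^22b+q^2)^{1/2}+pq\\
&\le\cos(2a+2b).
\end{align*}
This is the claim, because $A=2\pi(1-\Re Z)$.
\end{proof}

\section{The Brunn--Minkowski inequality}\label{sec:BM}
In this section, we maximize the deficit
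\[
\delta(K,L)=\rho(K)+\rho(L)-\rho(KL)
\]
over the inner parallel bodies of $K$ and $L$, and show that Theorem~\ref{thm:quad} rules out a positive maximum. Inner parallel bodies need not be smooth, so we first extend our inequalities to $\K_R$.

\subsection{Parallel bodies}
\begin{lem}\label{lem:steiner}
Let $0<R<\pi/2$. The functions $V(KL)$ and $A(KL)$ are defined and continuous on $\K_R\times\K_R$, and uniformly on this set
\[
V((KL)^t)=V(KL)+tA(KL)+O(t^2).
\]
For convex bodies $K,L\in\K_R$, the inequality of Theorem~\ref{thm:quad}, the inequality \eqref{eq:acute} and the bound $m(KL)\ge1$ all hold.
\end{lem}

\begin{proof}
Fix $R<R'<\pi/2$ and $0<\tau<\pi/2-R'$. Suppose first that $K,L\in\K_{R'}$ are ovaloids and $0\le t\le\tau$. Then $(KL)^t=KL^t$, and $L^t=LB_t$ is an ovaloid by Lemma~\ref{lem:balls}(iv). Proposition~\ref{prop:product} and Lemmas~\ref{lem:Z} and~\ref{lem:W} give
\[
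V((KL)^t)=2\pi\big(W(KL)+t\big)-\pi\Im\big(e^{2it}Z(KL)\big).
\]
As a function of $t$, this belongs to the compact set $\mathcal C$ of linear combinations of $1,t,\cos2t,\sin2t$ that map $[0,\tau]$ into $[0,2\pi^2]$.

Now let compact sets $X_l$ converge to $X$, and assume that each function $t\mapsto V(X_l^t)$ lies in $\mathcal C$. Let $\psi\in\mathcal C$ be a limit point of these functions. For $0<\varepsilon<t$ and large $l$ we have $X^{t-\varepsilon}\subset X_l^t\subset X^{t+\varepsilon}$. Since $\psi$ is continuous, it follows that $V(X^t)=\psi(t)$ for $0<t<\tau$, and for $t=0$ by monotone convergence. In particular, $\psi$ is the only limit point.

By Lemma~\ref{lem:balls}(iii), the function $t\mapsto V((KL)^t)$ on $[0,\tau)$ is thus given by an element of $\mathcal C$ for all $K,L\in\K_R$. The same argument shows that this element depends continuously on $(K,L)$. This proves the first assertion. Taking one factor to be $\{1\}$ gives the continuity of $V(K)$ and $A(K)$. The inequalities then follow from the case of ovaloids by continuity on $\K_{R'}$.
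\end{proof}

\begin{lem}\label{lem:inner}
If $K,L\in\K_R$ are convex bodies, then
\[
\liminf_{t\to0^+}\frac{\delta(K_t,L)-\delta(K,L)}t\ge m(KL)-m(K).
\]
The analogous statement holds for $L_t$.
\end{lem}

\begin{proof}
By the coarea formula, $V(K)-V(K_t)=\int_0^tA(K_s)\,ds=tA(K)+o(t)$. Hence $\rho(K)-\rho(K_t)=t\,m(K)+o(t)$. On the other hand, $(K_tL)^t=B_tK_tL\subset KL$. Lemmas~\ref{lem:steiner} and~\ref{lem:balls}(ii) therefore give
\[
V(KL)-V(K_tL)\ge tA(K_tL)+O(t^2)=tA(KL)+o(t).
\]
So $\rho(KL)-\rho(K_tL)\ge t\,m(KL)+o(t)$. For the second factor, use $(KL_t)^t=KL_tB_t\subset KL$.
\end{proof}

\subsection{A comparison of triangles}
For balls, the triangle of Theorem~\ref{thm:quad} is inscribed in a circle of radius $\sqrt\pi$, and $v(r)/2$ is the area of a circular segment with chord $\sqrt{v'(r)}$. The next lemma compares an arbitrary triangle with this model.

\begin{lem}\label{lem:triangle}
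Let $0<r_1,r_2<\pi/2$ and $0<r_3\le r_1+r_2$, and assume that $D=v(r_3)-v(r_1)-v(r_2)$ is nonnegative. Let $A_l=m_lv'(r_l)$ for $l=1,2,3$, where $m_1,m_2\ge m_3\ge1$. Suppose that
\[
|A_1-A_2|\le A_3,\qquad A_1A_2-\tfrac14(A_3-A_1-A_2)^2\le D^2.
\]
Then $r_3=r_1+r_2$ and $m_1=m_2=m_3=1$.
\end{lem}

\begin{proof}
Choose $0<s_1\le r_1$ and $0<s_2\le r_2$ with $s_1+s_2=r_3$. Put $a_l=(A_l/\pi m_3)^{1/2}$. Then $a_1\ge2\sin s_1$, $a_2\ge2\sin s_2$ and $a_3=2\sin r_3$. The numbers
\[
p_1=\frac{a_3^2+a_1^2-a_2^2}{2a_3},\qquad p_2=\frac{a_3^2+a_2^2-a_1^2}{2a_3}
\]
are nonnegative and add up to $a_3$. Let $H=a_1^2-p_1^2=a_2^2-p_2^2$, which plays the role of the squared height over the side $a_3$. By hypothesis,
\[
a_3^2H=a_1^2a_2^2-\tfrac14(a_3^2-a_1^2-a_2^2)^2\le\Big(\frac D{\pi m_3}\Big)^2.
\]
The numbers $q_1=2\sin s_1\cos s_2$ and $q_2=2\sin s_2\cos s_1$ also add up to $a_3$. By symmetry we may assume that $p_1\le q_1$. Then
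\begin{equation}\label{eq:height}
H=a_1^2-p_1^2\ge4\sin^2s_1-q_1^2=4\sin^2s_1\sin^2s_2.
\end{equation}
Consequently
\[
D\le v(r_3)-v(s_1)-v(s_2)=4\pi\sin r_3\sin s_1\sin s_2\le\pi a_3\sqrt H\le\frac D{m_3}\le D.
\]
Equality holds throughout, so $s_1=r_1$, $s_2=r_2$ and $m_3=1$. Equality in \eqref{eq:height} forces $a_1=2\sin r_1$ and $p_1=q_1$. Then $p_2=q_2$, and $a_2^2=H+q_2^2=4\sin^2r_2$. Thus $m_1=m_2=1$.
\end{proof}

\subsection{Proof of the main theorem}
\begin{proof}[Proof of Theorem~\ref{thm:BM}]
Suppose first that $K,L\in\K_R$ and $\delta(K,L)>0$. By Lemmas~\ref{lem:balls}(ii) and~\ref{lem:steiner}, the function $(s,t)\mapsto\delta(K_s,L_t)$ is continuous on $[0,t_K]\times[0,t_L]$, so it attains a positive maximum. If $s=t_K$, then $K_s$ has volume zero and $K_sL_t$ contains a translate of $L_t$, so $\delta(K_s,L_t)\le0$. The same holds if $t=t_L$. Hence the maximum is attained with $s<t_K$ and $t<t_L$.

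Replace $K$ and $L$ by the maximizing pair. Lemma~\ref{lem:inner} gives $m(KL)\le m(K)$ and $m(KL)\le m(L)$. By Lemma~\ref{lem:steiner} and \eqref{eq:kemp}, the radii $\rho(K),\rho(L),\rho(KL)$ and the corresponding areas satisfy all the hypotheses of Lemma~\ref{lem:triangle}. Hence $\delta(K,L)=0$, a contradiction.

For arbitrary convex bodies, take $K^{(l)}\downarrow K$ and $L^{(l)}\downarrow L$ as in Lemma~\ref{lem:balls}(i). By compactness $K^{(l)}L^{(l)}\downarrow KL$. Therefore $\delta(K,L)=\lim\delta(K^{(l)},L^{(l)})\le0$.

Balls clearly give equality. Conversely, assume that $\delta(K,L)=0$. Choose positive numbers $\varepsilon_l\to0$ with $\delta(K^{(l)},L^{(l)})\ge-\varepsilon_l^2$, and let $(s_l,t_l)$ maximize
\[
\delta\big(K^{(l)}_s,L^{(l)}_t\big)-\varepsilon_l(s+t).
\]
Denote the maximizing pair by $K',L'$, omitting the index $l$. Since $\delta\le0$, we have $s_l+t_l\le\varepsilon_l$ and $\delta(K',L')\ge-\varepsilon_l^2$. For large $l$ we have $K_{s_l}\subset K'\subset K^{(l)}$, so $K'\to K$. Likewise $L'\to L$, and hence $\rho(K'L')\to\rho(K)+\rho(L)$. Lemmas~\ref{lem:steiner} and~\ref{lem:inner} give
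\[
1\le m(K'L')\le\min\{m(K'),m(L')\}+\varepsilon_l.
\]
Pass to a subsequence along which $m(K'L')$ converges, say to $m_3$. Taking limits in the inequalities of Lemma~\ref{lem:steiner}, we see that Lemma~\ref{lem:triangle} applies with $r_1=\rho(K)$, $r_2=\rho(L)$, $r_3=r_1+r_2$, $m_1=m(K)$ and $m_2=m(L)$. It gives $m(K)=m(L)=1$. By the equality case of \eqref{eq:iso}, both bodies are balls.
\end{proof}

\subsection{The inequalities of Wulff and Petty}
\begin{proof}[Proof of Corollary~\ref{cor:Wulff}]
(i) Both sides are continuous in $K$. For the left side, write the boundaries as radial graphs in a gnomonic chart; their derivatives converge boundedly almost everywhere. We may thus assume that $K$ is an ovaloid.

Let $L$ be the radial projection of $1+\varepsilon P$ to $S^3$. It is a convex body with $\rho(L)=\varepsilon r_P+o(\varepsilon)$. Let $\phi$ be the signed distance to $\partial K$, negative inside $K$. A point $z$ near $\partial K$ lies in $KL$ exactly when
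\[
0\ge\min_{y\in L}\phi(z\bar y)=\phi(z)-\varepsilon h_P(\bar z\,\nabla\phi(z))+O(\varepsilon^2).
\]
Hence
\[
V(KL)=V(K)+\varepsilon\int_{\partial K}h_P(\bar x\,n)\,dA+o(\varepsilon).
\]
Theorem~\ref{thm:BM} gives $V(KL)\ge v(\rho(K)+\rho(L))$. Comparing the terms of first order in $\varepsilon$ proves (i).

(ii) Let $\sigma$ be the image of the area measure of $\partial K$ under $x\mapsto\bar x\,n(x)$. A coset of $\exp(\R e)$ is a great circle, so it meets $K$ in an arc or not at all. Therefore
\[
b_K(e)=\frac12\int_{S^2}|\langle e,\nu\rangle|\,d\sigma(\nu).
\]
As $b_K>0$, the measure $\sigma$ is not carried by a great circle. Its centroid is $0$, because left-invariant vector fields are divergence free. By Minkowski's existence theorem \cite[Sec.~8.2]{Sch}, $\sigma$ is the surface area measure of a convex body $P\subset\R^3$. Then $b_K(e)$ is the area of the projection of $P$ along $e$, and Petty's projection inequality \cite[Sec.~10.9]{Sch} states that the left side of (ii) is at least $\pi r_P^2$. Finally, part (i) gives
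\[
4\pi r_P^3=\int_{S^2}h_P\,d\sigma\ge4\pi r_P\sin^2\rho(K),
\]
so $r_P^2\ge\sin^2\rho(K)$.
\end{proof}

\end{document}
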